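\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\nalg}{n_{\mathrm{alg}}}
\newcommand{\SoS}{\mathrm{SoS}}
\newcommand{\Supp}{\mathrm{Support}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title{Sparse Linear Regression below $2k\log(p/k)$ Samples.\\ A Sharp Barrier for Sum-of-Squares and Branch-and-Bound.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the recovery of a $k$-sparse binary vector $\beta^*\in\R^p$ from $Y=X\beta^*+W\in\R^n$, where $X$ has iid standard Gaussian entries and $W$ is Gaussian noise of variance $\sigma^2=o(k)$. Methods based on the $\ell_1$ norm need $\nalg=2k\log(p/k)$ samples, although far fewer samples identify $\beta^*$. It is conjectured that this gap is computational.

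We prove unconditionally, and with the sharp constant, that the gap persists for the two standard ways of strengthening a convex relaxation. Let $n\le(2-\epsilon)k\log(p/k)$ and let $q=\min\{k,p/k\}$ be at least polylogarithmic in $p$. First, the sum-of-squares relaxation of best subset selection of degree $q^{\Omega(\epsilon)}$ has an optimal solution which fits the data exactly and vanishes on the entire true support. Above $\nalg$ degree two already succeeds, so all these levels of the hierarchy have the same threshold. Second, for $\sigma>0$, every variable-branching branch-and-bound tree needs $\binom pk^{\Omega(\epsilon^3)}$ leaves, even if it solves this relaxation at each node. Both results follow from a deterministic theorem, which turns a flat fractional solution of an incoherent linear system into a Boolean pseudo-solution of polynomial degree. Its proof is based on a cluster expansion for a hard-core gas.
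\end{abstract}

\section{Introduction}

We work with the linear model $Y=X\beta^*+W$. The matrix $X\in\R^{n\times p}$ has iid $N(0,1)$ entries, the noise $W\in\R^n$ is independent of $X$ and has iid $N(0,\sigma^2)$ entries, and $\beta^*\in\{0,1\}^p$ has exactly $k$ non-zero coordinates, with $k/p\to0$. The statistician sees $(Y,X)$ and knows $k$. The maximum likelihood estimator solves the best subset selection problem
$$(\Phi_2)\qquad \min\ \|Y-X\beta\|_2^2\quad\text{s.t.}\quad \beta\in\{0,1\}^p,\ \ \textstyle\sum_j\beta_j=k.$$
For small $k$ it recovers almost all of the support from about $n^*=2k\log(p/k)/\log(1+k/\sigma^2)$ samples \cite{GZa,RXZ}. On the other hand, $\ell_1$ minimization has its threshold at
$$\nalg:=2k\log(p/k),$$
see \cite{DT,CRPW}, and \cite{Wai} for support recovery by the LASSO. The ratio $\nalg/n^*$ diverges whenever $\sigma^2=o(k)$. Unless the noise is exponentially small, in which case lattice reduction applies \cite{ZG}, no efficient algorithm is known below $\nalg$.

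Gamarnik and Zadik \cite{GZa,GZb} conjectured that the problem is hard for $n^*\le n\le ck\log p$, where $c$ is a small constant. For $k\le\exp(C\sqrt{\log p})$ they showed that $(\Phi_2)$ has the Overlap Gap Property in this range, and that the LASSO is not $\ell_2$-stable there for a wide range of tuning parameters. Later evidence concerns Markov chains \cite{CSZ} and low-degree polynomials for an associated detection problem \cite{FP,AV}. For $k=p^\theta$ the detection threshold of \cite{FP} approaches $\nalg$ only as $\theta\to0$, and it is $o(\nalg)$ for $\theta\ge1/2$. The reductions in \cite{GVV,KKMR,BDT} concern correlated designs, or a regime where the signal is not identifiable.

The failure of the LASSO leaves open the possibility that the $\ell_1$ norm is simply too weak a relaxation of sparsity. Much work has gone into two remedies. One is to use tighter convex relaxations, in particular semidefinite ones \cite{PWE,DZ,CL}. The systematic form of this idea is the sum-of-squares (SoS) hierarchy \cite{Las,Par}, whose level $D$ is a semidefinite program of size $p^{O(D)}$ and whose level $k+1$ solves $(\Phi_2)$ exactly. The other is to combine a relaxation with branching, as exact solvers for best subset selection do \cite{BKM,HMS}. This paper asks whether either remedy lowers the threshold.

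SoS lower bounds of growing degree are known for several dense random problems, including planted clique \cite{BHKKMP}, Boolean vectors in random subspaces \cite{GJJPR} and sparse PCA \cite{PR}. They rely on pseudo-calibration. Kunisky \cite{Kun} gave deterministic incoherence conditions for extending non-singular degree two moments on $\{\pm1\}^N$ to slowly growing degree. We are not aware of a published lower bound of this kind for the regression model above.

\section*{Results}

We show that neither remedy helps. Let $q=\min\{k,p/k\}$ be at least a suitable power of $\log p$, and let $n\le(2-\epsilon)k\log(p/k)$.

(a) At every level $D\le q^{c\epsilon}$, and for every $\sigma\ge0$, the SoS relaxation of $(\Phi_2)$ has a feasible point which satisfies $X\beta=X\beta^*$ exactly and vanishes on $\Supp(\beta^*)$. When $\sigma^2=o(k)$ it has an \emph{optimal} point vanishing on $\Supp(\beta^*)$. Above $\nalg$ the first level succeeds. For $k=p^\theta$ with any $\theta\in(0,1)$, relaxations of size $\exp(p^{\Omega(1)})$ therefore have the same threshold as $\ell_1$ minimization, including the constant $2$.

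(b) The failure survives adaptive fixing of variables. If $0<\sigma^2=o(k)$, then every branch-and-bound tree for $(\Phi_2)$ has at least $\binom pk^{c\epsilon^3}$ leaves. This holds for any rule for choosing the branching variable, with the level $D$ relaxation at every node, and even if the optimum is supplied in advance. Up to the constant in the exponent, this is the cost of exhaustive search.

No conjecture is assumed. As usual for such bounds, they describe what the relaxation can certify and which optimal solutions it has. They do not exclude all polynomial time algorithms. We also do not treat the cases where $k$ or $p/k$ is below a fixed power of $\log p$.

\subsection*{Beyond the Gaussian Design}

The core of the paper, Theorem \ref{det}, involves no randomness. It needs only a coherence bound, approximate isotropy and a bound on a third moment tensor. Gaussianity is used only in Section 3, mainly to find columns with these properties. The constant $2$ comes from that step.

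\section*{Notation}

For a matrix, $\|\cdot\|$ is the operator norm. We write $[N]=\{1,\dots,N\}$, $\beta^S=\prod_{j\in S}\beta_j$, $\one_S$ for the indicator of $S$, and $\mathbf e_j$ for the standard basis vectors. Logarithms are natural. An event holds w.h.p.\ if its probability tends to one as $p\to\infty$ with $\epsilon$ fixed.

\section*{Structure of the Paper}

Section 2 states the results and explains the method. Section 3 derives the results on regression from the deterministic theorem. Section 4 proves the deterministic theorem.

\section{Main Results and Proof Ideas}

\begin{definition}
A \textbf{pseudo-expectation} of degree $2D$ is a linear functional $\pE$ on polynomials in $\beta$ of degree at most $2D$ such that $\pE[1]=1$, $\pE[f^2]\ge0$ for $\deg f\le D$, and $\pE[(\beta_j^2-\beta_j)f]=0$ for all $j$ and $\deg f\le 2D-2$. It \textbf{satisfies} an affine equation $\ell(\beta)=0$ if $\pE[\ell f]=0$ for $\deg f\le 2D-1$.
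\end{definition}

The level $D$ relaxation of $(\Phi_2)$ is
$$(\SoS_D)\qquad \min\ \pE\|Y-X\beta\|_2^2\quad\text{s.t.}\quad \pE\text{ has degree }2D\text{ and satisfies }\textstyle\sum_j\beta_j=k.$$
Each of Theorems \ref{main}, \ref{bb} and \ref{ball} asserts that there are absolute constants $c,C>0$ for which its statement holds for every fixed $\epsilon\in(0,1)$, under the assumption
\begin{equation}\label{regime}
q:=\min\{k,p/k\}\ge(\log p)^{C/\epsilon},\qquad 1\le D\le q^{c\epsilon}.
\end{equation}

\subsection{Below $\nalg$ samples: Failure of Sum-of-Squares and of Branch-and-Bound}

\begin{theorem}\label{main}
Assume (\ref{regime}) and $n\le(2-\epsilon)k\log(p/k)$. Then the following hold w.h.p.
\begin{itemize}
\item[(1)] For any $\sigma\ge0$, some feasible point of $(\SoS_D)$ satisfies $X\beta=X\beta^*$ and $\beta_j=0$ for all $j\in\Supp(\beta^*)$.
\item[(2)] If $\sigma^2=o(k)$, some feasible point satisfies $X\beta=Y$ and $\beta_j=0$ for all $j\in\Supp(\beta^*)$. This point is optimal, and $\|\pE[\beta]-\beta^*\|_2\ge\sqrt k$.
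\end{itemize}
\end{theorem}

In part (1) the residual vector is exactly the true one. Hence no other loss function, and no constraint on the residual, can separate this point from $\beta^*$.

\begin{remark}
The signal need not be binary. Let $\beta^*$ be any fixed exactly $k$-sparse vector and $a=\|\beta^*\|_2/\sqrt k$. The proof of part (1), applied to $\beta^*/a$, gives a pseudo-expectation in Boolean variables $z$ such that $\beta=az$ satisfies $\beta_j(1-z_j)=0$, $\sum_jz_j=k$ and $X\beta=X\beta^*$, while $z=0$ on $\Supp(\beta^*)$. So part (1) also holds for the usual formulation of the constraint $\|\beta\|_0\le k$ with real coefficients.
\end{remark}

A \emph{branch-and-bound tree} is a binary tree in which each inner node picks a variable not fixed so far, and its two children fix it to $0$ and to $1$. The relaxation at a node is $(\SoS_D)$ with the equations along its path added. The tree is \emph{complete} if at every leaf the relaxation is infeasible or has value at least the optimum of $(\Phi_2)$. This covers pruning by infeasibility, by bound and by integrality.

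\begin{theorem}\label{bb}
Assume (\ref{regime}), $n\le(2-\epsilon)k\log(p/k)$ and $0<\sigma^2=o(k)$. Then w.h.p.\ every complete branch-and-bound tree has at least $\binom pk^{c\epsilon^3}$ leaves.
\end{theorem}

Both theorems follow from a statement which is uniform over the right hand side. It says that the hierarchy regards \emph{every} point of a large ball as an average of $k$ columns.

\begin{theorem}\label{ball}
Assume (\ref{regime}) and $n\le kq^{c\epsilon}$. Then w.h.p.\ the following holds simultaneously for all integers $k'\in[k/2,k]$, all $\mu\in\R^n$ with $\|\mu\|_2^2\le(2-\epsilon)\log(p/k)$, and all $F\subseteq[p]$ with $|F|\le k(p/k)^{\epsilon/8}$. There is a pseudo-expectation of degree $2D$ satisfying
$$\textstyle\sum_j\beta_j=k',\qquad X\beta=k'\mu,\qquad \beta_j=0\ \text{ for all }j\in F.$$
\end{theorem}

\subsection{Above $\nalg$ samples: Success of the First Level}

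The matching positive statement is a direct consequence of known results on the $\ell_1$ norm.

\begin{proposition}\label{upper}
Let $k/p\to0$, $n\ge(2+\epsilon)k\log(p/k)$ and $D\ge1$. Then w.h.p.\ every optimal point of $(\SoS_D)$ has $\|\pE[\beta]-\beta^*\|_2\le C_\epsilon\sigma$, where $C_\epsilon$ depends only on $\epsilon$. In particular, rounding $\pE[\beta]$ makes $O(\sigma^2)$ errors.
\end{proposition}

\subsection{From Fractional Solutions to Pseudo-Solutions}

\begin{theorem}\label{det}
There are absolute constants $c_0\in(0,1/10)$ and $\tau_0>0$ with the following property. Let $0<\tau<\tau_0$ and $\Lambda=\tau^{-c_0}$. Suppose that $k\ge1/\tau$, $2k/N\le\tau^2$ and $\log N\le\Lambda$. Let $m_1,\dots,m_N\in[\frac k{2N},\frac{2k}N]$ have sum $k$, and let the vectors $u_j=(z_j,x_j)$, $j\in[N]$, satisfy
\begin{itemize}
\item[(A1)] $\|z_j\|_2^2\le\Lambda/k$, $\ \|x_j\|_2^2\le\Lambda$, and $|\langle x_i,x_j\rangle|\le\Lambda/\sqrt k$ for $i\ne j$;
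\item[(A2)] $\|\sum_jm_ju_ju_j^T-I\|\le\tau$;
\item[(A3)] $\|\sum_jm_jx_j(x_j\otimes x_j)^T\|\le\tau$.
\end{itemize}
Then some pseudo-expectation of degree $2\lfloor\Lambda\rfloor$ satisfies $\sum_j(\beta_j-m_j)u_j=0$.
\end{theorem}

We now describe the ideas. The number of columns whose component along $\mu$ is close to $\|\mu\|_2$ is roughly $p\exp(-\|\mu\|_2^2/2)$. This is much larger than $k$ as long as $\|\mu\|_2^2\le(2-\epsilon)\log(p/k)$. Spreading mass $k$ almost evenly over such columns gives the fractional solution $m$.

To prove Theorem \ref{det} we view the support of $\beta$ as a gas with density $m$ and pair correlation $1+h$. We choose $h$ to equal $-1$ on the diagonal and to act as $-I$ on the constraint vectors. The higher moments are given by a truncation of the classical expansion of correlation functions in terms of $h$ \cite{Stell}. The first property of $h$ makes the moments Boolean. The second makes them satisfy the linear equations, up to a truncation error which we then remove.

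For positivity we factor the moment matrix along leftmost and rightmost minimum vertex separators. This idea is due to Barak et al.\ \cite{BHKKMP}. In their setting the vertices of a graph carry distinct labels, so the factorization is only approximate and has to be corrected recursively. Here the labels are unrestricted and exclusion is encoded in $h$, so the factorization is \emph{exact}. The price is that the diagonal of $h$ is not small. We must therefore show that the sum over the $2^{\Theta(\nu^2)}$ graphs on $\nu$ vertices cancels down to the size of $\nu^{O(\nu)}$ terms.

\section{Proofs of Theorems \ref{main}, \ref{bb} and \ref{ball}}

In this section we assume Theorem \ref{det}. For Theorem \ref{ball} we take $c=c_0/80$ and $C=1/c$, and set
$$\tau=q^{-\epsilon/40},\qquad\Lambda=\tau^{-c_0},\qquad N=2\lceil k\tau^{-8}\rceil,\qquad r=\lceil\tau^3N\rceil.$$
Then $n\le k\sqrt\Lambda\le r$, $\ \log p\le\sqrt\Lambda$, $\ D\le\Lambda$ and $N\le p$.

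\subsection{An Auxiliary Lemma}

Call vectors $v_j=(1,\zeta_j,\gamma_j)\in\R\times[-2,2]\times\R^{n-1}$, $j\in[N]$, a \emph{good configuration} if the following hold, where $C_1$ is a large absolute constant.
\begin{itemize}
\item[(G1)] $\|\gamma_j\|_2^2\le C_1k\sqrt\Lambda$, and $|\langle\gamma_i,\gamma_j\rangle|\le C_1\sqrt{k\Lambda}$ for $i\ne j$.
\item[(G2)] $\|\frac1N\sum_jv_jv_j^T-I\|\le C_1\tau^3$.
\item[(G3)] $\|\sum_{j\in S}v_jv_j^T\|\le C_1r\sqrt\Lambda$ whenever $|S|\le2r$.
\item[(G4)] $\|\sum_j\gamma_j(\gamma_j\otimes\gamma_j)^T\|\le C_1k\Lambda\sqrt N$.
\end{itemize}

\begin{lemma}\label{select}
Fix $\mu_0$ with $\|\mu_0\|_2^2\le(2-\epsilon)\log(p/k)$, and use an orthonormal basis of $\R^n$ in which $\mu_0$ is a multiple of the first vector. Fix a set of at least $\frac14p(p/k)^{-\epsilon/8}$ columns of $X$. With probability at least $1-3\exp(-k\tau^{-2})$, this set contains $N$ columns for which the vectors $(1,X_j-\mu_0)$ agree with a good configuration in all but at most $r$ positions.
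\end{lemma}

\begin{proof}
Write $X_j-\mu_0=(\zeta_j,\gamma_j)$. Each of the windows $[1,1+\tau^3]$ and $[-1-\tau^3,-1]$ contains $\zeta_j$ with probability at least
$$\tau^3(2\pi)^{-1/2}e^{-(\|\mu_0\|_2+2)^2/2}\ge\tau^3(p/k)^{-1+\epsilon/2-o(1)}.$$
So the expected number of columns in each window is at least $k\tau^3(p/k)^{\epsilon/3}\ge k\tau^{-10}\ge N$. By the Chernoff bound, with probability at least $1-2e^{-N/8}$ we can select the first $N/2$ columns from each window. Condition on all the $\zeta_j$. The selected $\gamma_j$ are iid standard Gaussian vectors.

We claim that the selected configuration is good with probability at least $1/2$. Property (G1) is a union bound. Recall that the singular values of an $a\times b$ Gaussian matrix with $a\ge b$ lie within $\sqrt b+t$ of $\sqrt a$ with probability at least $1-2e^{-t^2/2}$ \cite{DS}. Together with the choice of windows, this bounds the left side of (G2) by $O(\tau^3+\sqrt{n/N})=O(\tau^3)$. After a union bound it also bounds the left side of (G3) by $O(n+r\log p)$.

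For (G4), the matrices $M_j=\gamma_j(\gamma_j\otimes\gamma_j)^T$ are odd in $\gamma_j$, so we may multiply them by independent random signs. The expected norm over the signs is at most $\sqrt{2b\log(n+n^2)}$, where $b=\max\{\|\sum M_jM_j^T\|,\|\sum M_j^TM_j\|\}$ \cite[Theorem 4.1.1]{Tropp}. With high probability
$$b\le\max_j\|\gamma_j\|_2^4\,\Big\|\sum_j\gamma_j\gamma_j^T\Big\|=O(k^2\Lambda N),$$
and Markov's inequality proves the claim.

Finally, consider the least number of $\gamma_j$'s which must be changed to reach a good configuration. It changes by at most one when one $\gamma_j$ changes, and it vanishes with probability at least $1/2$. By the bounded differences inequality its mean is at most $\sqrt N$, and it exceeds $r$ with probability at most $e^{-r^2/N}\le\exp(-k\tau^{-2})$.
\end{proof}

\subsection{Proofs of the Theorems}

\begin{proof}[Proof of Theorem \ref{ball}]
Split the columns into $\lceil(p/k)^{\epsilon/8}\rceil$ groups of nearly equal size. Take a $\tau^3$-net of the ball of allowed vectors $\mu$, with $\exp(O(n\log p))\le\exp(O(k\Lambda))$ points. W.h.p.\ the conclusion of Lemma \ref{select} holds for all groups and all net points. The rest of the proof is deterministic.

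Given $k',\mu,F$, choose a net point $\mu_0$ within $\tau^3$ of $\mu$, and a group with at most $k\le r$ elements of $F$. Let $(v_j)$ be the corresponding good configuration. Discard the positions which lie in $F$ or at which $v_j\ne(1,X_j-\mu_0)$. This leaves a set $\mathcal J$ of at least $N-2r$ positions. By (G2) and (G3),
\begin{equation}\label{iso}
\Big\|\frac1N\sum_{j\in\mathcal J}v_jv_j^T-I\Big\|=O(\tau^3\Lambda).
\end{equation}
The first column of this matrix shows that $\frac1N\sum_{\mathcal J}v_j$ is within $O(\tau^3\Lambda)$ of $(1,\mu-\mu_0)$.

Let $\xi$ be a unit vector. By (G3), the $r$ largest numbers $\langle v_j,\xi\rangle^2$ have sum $o(N)$, and each of the others is at most $C_1\sqrt\Lambda$. With (\ref{iso}) this gives $\frac1N\sum_{\mathcal J}|\langle v_j,\xi\rangle|\ge1/\Lambda$. Hence the convex set $\{\frac1N\sum_{\mathcal J}t_jv_j:\|t\|_\infty\le1\}$ contains the ball of radius $1/\Lambda$. So there is $t$ with
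$$\|t\|_\infty=O(\tau^3\Lambda^2),\qquad\frac1N\sum_{j\in\mathcal J}(1+t_j)v_j=(1,\mu-\mu_0).$$

We apply Theorem \ref{det} on $\mathcal J$, with total mass $k'$ and
$$m_j=k'(1+t_j)/N,\qquad z_j=(1,\zeta_j)/\sqrt{k'},\qquad x_j=\gamma_j/\sqrt{k'}.$$
Condition (A1) follows from (G1), and (A2) from (\ref{iso}). With weights $k'/N$ on the whole good configuration, the left side of (A3) would be $O(\Lambda\sqrt{k/N})=O(\Lambda\tau^4)$ by (G4). For any reals $c_j$, the Cauchy--Schwarz inequality gives
$$\Big\|\sum_jc_jx_j(x_j\otimes x_j)^T\Big\|\le\max_j\|x_j\|_2\,\Big\|\sum_j|c_j|x_jx_j^T\Big\|.$$
By (G2) and (G3), discarding and reweighting therefore add $O(\tau^3\Lambda^3)$, and (A3) holds. The resulting pseudo-expectation satisfies $\sum_{\mathcal J}\beta_j(1,X_j-\mu_0)=k'(1,\mu-\mu_0)$. Setting $\beta_j=0$ outside $\mathcal J$ completes the proof.
\end{proof}

In the next two proofs we use Theorem \ref{ball} with $\epsilon/2$ in place of $\epsilon$. Its hypotheses hold after adjusting $c$ and $C$, because $n\le2k\log p$.

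\begin{proof}[Proof of Theorem \ref{main}]
The vectors $X\beta^*$ and $Y$ have iid centered Gaussian entries of variance $k$ and $k+\sigma^2$ respectively. So w.h.p.\ $\mu=X\beta^*/k$ has $\|\mu\|_2^2\le(2-\epsilon+o(1))\log(p/k)$, and the same holds for $\mu=Y/k$ if $\sigma^2=o(k)$. Apply Theorem \ref{ball} with $k'=k$ and $F=\Supp(\beta^*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bb}]
Let $\delta$ be a small absolute multiple of $\epsilon^2$, and put $\ell=\lfloor\delta k\rfloor$ and $M=\lfloor k(p/k)^{\epsilon/16}\rfloor$. By a union bound, w.h.p.\ every $S$ with $|S|\le\ell$ has
$$\|X\one_S\|_2\le\sqrt\ell\,\Big(\sqrt n+\sqrt{4k\log(ep/k)}\Big)\le4k\sqrt{\delta\log(p/k)}.$$
Therefore $\mu_S=(Y-X\one_S)/(k-|S|)$ has $\|\mu_S\|_2^2\le(2-\epsilon/2)\log(p/k)$ for all these $S$.

Consider a node of depth at most $M$. Let $F$ be its set of fixed variables, and suppose that the set $S$ of variables fixed to one has $|S|\le\ell$. Apply Theorem \ref{ball} to $k-|S|$, $\mu_S$ and $F$, and then reset the coordinates in $S$ to one. This shows that the relaxation at the node has value zero. Since $\sigma>0$, the optimum of $(\Phi_2)$ is almost surely positive. So the node is not a leaf of a complete tree.

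It follows that every binary string of length $M$ with $\ell$ ones describes a path from the root. The number of leaves is thus at least $\binom M\ell\ge(p/k)^{\epsilon\ell/16}$. As $\binom pk\le(p/k)^{2k}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Put $\hat\beta=\pE[\beta]$. Then $\hat\beta\ge0$ and $\|\hat\beta\|_1=k$, so $\hat\beta-\beta^*$ lies in the descent cone of the $\ell_1$ norm at $\beta^*$. Also $\|Y-X\hat\beta\|_2^2\le\pE\|Y-X\beta\|_2^2\le\|W\|_2^2$, so w.h.p.\ $\|X(\hat\beta-\beta^*)\|_2\le3\sigma\sqrt n$. The unit vectors of the cone have Gaussian width $w$ with $w^2\le2k\log(p/k)+O(k)$ \cite[Proposition 3.10]{CRPW}. By Gordon's theorem \cite{Gor}, with probability at least $1-e^{-t^2/2}$ each of them has $\|Xv\|_2\ge\sqrt{n-1}-w-t$. For $t=n^{1/4}$ this is at least a constant multiple of $\sqrt n$, and the result follows.
\end{proof}

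\section{The Cluster Expansion and the Proof of Theorem \ref{det}}

In this section the hypotheses of Theorem \ref{det} are in force, and
$$D=\lfloor\Lambda\rfloor,\qquad T=\lceil\Lambda^4\rceil,\qquad\eta=\tau^{1/30000}.$$
Constants in $O(\cdot)$ are absolute and do not depend on $c_0$. We choose $c_0$ small in terms of them, and then $\tau_0$ small in terms of $c_0$. A quantity is \emph{negligible} if it is at most $N^{O(D)}\eta^{T/2}$ in absolute value. Since $D^2\log N\le\Lambda^3$, a negligible quantity is smaller than any bound of the form $N^{-O(D^2)}$.

\subsection{Preliminaries}

For $j\in[N]^V$ put $m^j=\prod_{v\in V}m_{j_v}$. The norm $\|f\|$ of a function on $[N]^V$ is its $L^2$ norm with these weights. A kernel $h$ acts by $(hf)(i)=\sum_jm_jh(i,j)f(j)$.

The \emph{frame bound} of a family of vectors $(\phi_j)_{j\in[N]}$ is $\|\sum_jm_j\phi_j\phi_j^T\|^{1/2}$. Its \emph{size} is the larger of its frame bound and $\max_j\|\phi_j\|_2$. For example, $(\mathbf e_j)$ has size one and frame bound at most $\tau$. Let $\|h\|_*$ be the infimum of the product of the two sizes over all factorizations $h(i,j)=\langle\phi_i,\phi_j'\rangle$. Direct sums show that this is a norm. It dominates the entries of $h$ and its operator norm. For a diagonal kernel it equals the largest absolute entry, so erasing the diagonal of a kernel at most doubles it.

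\begin{lemma}\label{kernel}
There is a symmetric kernel $h$ with the following properties.
\begin{itemize}
\item[(1)] $h(j,j)=-1$ and $\sum_lm_lh(j,l)u_l=-u_j$ for all $j$.
\item[(2)] The operator $K=I+h$ satisfies $(1-\tau)\Pi\preceq K\preceq(1+\tau)\Pi$, where $\Pi$ is the orthogonal projection onto $\{f:\sum_jm_jf(j)u_j=0\}$.
\item[(3)] $h=h_{\rm hard}+h_{\rm main}+h_{\rm flat}+h_{\rm weak}$, where $\|h_{\rm weak}\|_*=O(\Lambda\tau)$ and
$$h_{\rm hard}(i,j)=-\one_{i=j},\quad h_{\rm main}(i,j)=-\langle x_i,x_j\rangle\one_{i\ne j},\quad h_{\rm flat}(i,j)=-\langle z_i,z_j\rangle\one_{i\ne j}.$$
Moreover $\|h_{\rm main}\|_*$ and $\|h_{\rm flat}\|_*$ are $O(\Lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
Identify $f$ with the vector $(\sqrt{m_j}f(j))_j$. Let $U$ have columns $\sqrt{m_j}u_j$, and put $\Sigma=UU^T$ and $P=U^T\Sigma^{-1}U=I-\Pi$. By (A1) and (A2), $P_{jj}=O(\Lambda\tau^2)$. The entrywise square $\Pi\circ\Pi$ differs from $I$ by a matrix whose $j$th absolute row sum is at most $3P_{jj}$. So the system $(\Pi\circ\Pi)\delta=(P_{jj}-m_j)_j$ has a solution with $\|\delta\|_\infty=O(\Lambda\tau^2)\le\tau$.

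Let $\Delta=\mathrm{diag}(\delta)$, $K=\Pi(I+\Delta)\Pi$ and $h(i,j)=(K-I)_{ij}/\sqrt{m_im_j}$. Then (2) is clear. Also $K_{jj}=1-m_j$ and $KU^T=0$, which gives (1). For $i\ne j$,
$$h(i,j)+\langle u_i,u_j\rangle=\big\langle u_i,(I-\Sigma^{-1}+\Sigma^{-1}U\Delta U^T\Sigma^{-1})u_j\big\rangle-(\delta_i+\delta_j)\langle u_i,\Sigma^{-1}u_j\rangle.$$
The family $(u_j)$ has size at most $\sqrt{2\Lambda}$, and (3) follows.
\end{proof}

\begin{definition}
A \textbf{diagram} $\alpha=(G,A,B)$ is a simple graph $G$ on a finite set $V$, together with subsets $A,B\subseteq V$ which may overlap. Vertices in $A\cup B$ are \textbf{roots} and the others are \textbf{internal}. The diagram is \textbf{admissible} if every non-empty set of internal vertices has at least three neighbors outside itself.
\end{definition}

For functions $f$ on $[N]^A$ and $g$ on $[N]^B$ define
$$\alpha(f,g)=\sum_{j\in[N]^V}m^jf(j_A)g(j_B)\prod_{vw\in G}h(j_v,j_w).$$
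We call $j_v$ the \emph{label} of $v$. Labels need not be distinct. A \emph{coloring} declares each edge hard, main, flat or weak, and replaces $h$ on that edge by the corresponding kernel. Thus $\alpha(f,g)$ is the sum of the values of its colorings. Edges that are not hard are \emph{soft}.

A \emph{separation} is a map $s:V\to\{0,1,2\}$ such that $s\le1$ on $A$, $s\ge1$ on $B$, and no edge joins the values $0$ and $2$. Its \emph{order} is $|s|=|s^{-1}(1)|$. The pointwise minimum and maximum of two separations are separations, and
\begin{equation}\label{modular}
|s\wedge t|+|s\vee t|=|s|+|t|.
\end{equation}
By Menger's theorem, the minimum order equals the maximum number of disjoint paths from $A$ to $B$.

A diagram is \emph{middle} if $|A|=|B|$ and no separation has order less than $|A|$. It is \emph{left} if it has no edge inside $B$ and $\one_B$ is its only separation of order at most $|B|$. It is \emph{right} if exchanging $A$ and $B$ makes it left. Since $2-\one_A$ is always a separation, a left diagram either has $|A|>|B|$, or has $V=A=B$ and no edges.

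We can now define the candidate moments. For $j\in[N]^d$ let
$$R(j)=\sum_{\iota=0}^T\frac1{\iota!}\sum_G\ \sum_{j_{d+1},\dots,j_{d+\iota}}m_{j_{d+1}}\cdots m_{j_{d+\iota}}\prod_{vw\in G}h(j_v,j_w),$$
where $G$ ranges over the admissible graphs on $[d+\iota]$ with roots $[d]$. The function $R$ is symmetric, and it equals $1$ for $d=0$. Admissibility does not depend on the edges between roots. Hence $R(j)$ has the factor $\prod_{a<b\le d}(1+h(j_a,j_b))$, and
\begin{equation}\label{hardcore}
R(j)=0\quad\text{whenever two entries of $j$ coincide.}
\end{equation}
Set $\pE_0[\beta^S]=R(S)\prod_{j\in S}m_j$ for $|S|\le2D$, and extend by linearity and the rule $\beta_j^2=\beta_j$.

\subsection{Key Propositions}

The first proposition is the exact factorization. To \emph{glue} two diagrams means to identify the set $B$ of the first with the set $A$ of the second, keeping all other vertices distinct.

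\begin{proposition}\label{factor}
Every diagram arises in exactly one way by gluing a left, a middle and a right diagram, in this order. It is admissible if and only if all three parts are.
\end{proposition}

\begin{proof}
Let $d$ be the minimum order of a separation. By (\ref{modular}) there are a largest separation $s^+$ and a smallest separation $s^-$ of order $d$. Put $S^\pm=\{s^\pm=1\}$. The left part has vertices $\{s^+\le1\}$, the edges meeting $\{s^+=0\}$, and root sets $(A,S^+)$. The right part is defined symmetrically from $s^-$. The middle part is the graph induced on $\{s^-\le1\le s^+\}$, with root sets $(S^+,S^-)$. These parts partition the edges and glue to the diagram.

A separation of the left part, extended by $2$, is a separation of $G$ of the same order which is at least $s^+$. So the left part is left, and likewise the right part is right. A separation of the middle part, extended by $0$ on the left and $2$ on the right, is a separation of $G$. So the middle part is middle.

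Conversely, take any such gluing, with interfaces of size $d$. Each part has $d$ disjoint paths between its root sets. These concatenate, so the minimum order is $d$. The first interface defines a separation $s$ of order $d$. Any separation $t\ge s$ of order $d$ restricts to a separation of the left part of order $d$, so $t=s$. Thus $s=s^+$, and similarly the second interface gives $s^-$. This proves uniqueness.

An internal vertex of a part is internal in $G$ and has the same neighbors there. So the parts of an admissible diagram are admissible. Suppose now that the parts are admissible, but a non-empty internal set $I$ of $G$ has at most two outside neighbors. If $I$ avoids $S^+\cup S^-$, then its intersection with the internal vertices of some part violates the admissibility of that part. So by symmetry we may assume that there is $v\in I\cap S^+$.

One of the $d$ disjoint paths passes through $v$. On it $s^+=0$ before $v$ and $s^+=2$ after $v$, and its ends are outside $I$. Hence $I$ has exactly two outside neighbors $w,w'$, with $s^+(w)=0$ and $s^+(w')=2$. Change $s^+$ to $2$ on $I$ and to $1$ at $w$. The result is a strictly larger separation of order at most $d$, a contradiction.
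\end{proof}

The second proposition bounds a single colored diagram. Its proof is longer and is given in Subsection \ref{deferred}.

\begin{proposition}\label{norm}
Let $\alpha$ be a colored admissible middle diagram with $e$ soft edges and $\nu_0$ vertices outside $A\cap B$. Suppose that
\begin{itemize}
\item[(i)] no connected component is a single edge from $A\setminus B$ to $B\setminus A$;
\item[(ii)] no path of hard edges joins a vertex of $A\setminus B$ to another vertex of $A$, or a vertex of $B\setminus A$ to another vertex of $B$.
\end{itemize}
Then $|\alpha(f,g)|\le\eta^{e+\nu_0}\|f\|\|g\|$.
\end{proposition}

This bound gives no decay in the number of hard edges, so the sum over them must be handled by cancellation. Let $\mathcal G$ be a family of graphs on $V$. Define its \emph{cost} as the least value of $\sum_Z|c_Z|$ over all expansions
$$\one[G\in\mathcal G]=\sum_Zc_Z\,\one[G\text{ has no edge in }Z],$$
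where $Z$ ranges over sets of pairs. Cost is subadditive under disjoint unions and submultiplicative under intersections. Call $\mathcal G$ \emph{tame} if its cost is $(2\nu)^{O(\nu)}$, where $\nu=|V|$. (For bipartite graphs with a perfect matching, this expansion was studied in \cite{BN}.)

\begin{proposition}\label{cancel}
Fix $V,A,B$ with $1\le\nu\le5T$.
\begin{itemize}
\item[(1)] The middle graphs form a tame family. So do the left graphs, and so do the admissible graphs subject to any condition on their partition into connected components.
\item[(2)] Let $\mathcal G$ be tame and fix $f,g$. Suppose that every coloring of a graph of $\mathcal G$ has value at most $b\,\eta^{e/2}$ in absolute value, where $e$ is its number of soft edges. Then
$$\Big|\sum_{G\in\mathcal G}(G,A,B)(f,g)\Big|\le b\,\eta^{-\nu/8}.$$
\end{itemize}
\end{proposition}

\begin{proof}
(1) For middle graphs, let $\mathcal P$ be the poset of separations of order less than $|A|$. For left graphs, let it be the poset of separations of order at most $|B|$ other than the smallest separation $\one_B$. In both cases we have to expand $\one[\mathcal P=\emptyset]$.

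Suppose $\mathcal P\ne\emptyset$ and take $s_0\in\mathcal P$ of least order. It has least order among all separations, so (\ref{modular}) shows that $s\vee s_0\in\mathcal P$ for every $s\in\mathcal P$. The map $s\mapsto s\vee s_0$ is monotone and $s\le s\vee s_0\ge s_0$. A poset with such a map has a contractible order complex \cite[Section 10]{Bj}, so its reduced Euler characteristic is zero. Therefore in all cases
$$\one[\mathcal P=\emptyset]=\sum_{\mathcal C\text{ a chain in }\mathcal P}(-1)^{|\mathcal C|},$$
where the empty chain is included. A fixed chain of candidate maps lies in $\mathcal P$ exactly when $G$ avoids a certain set of pairs. A chain in $\{0,1,2\}^V$ has at most $2\nu+1$ elements, and it is determined by its length and two jump positions per vertex. So there are $(2\nu)^{O(\nu)}$ chains.

For admissibility we use the standard greedy certificate of connectivity. Build $H\subseteq G$ by going through the pairs in a fixed order. Skip a pair if its ends are already joined by three internally disjoint paths in $H$. Otherwise query it, and add it to $H$ if it is an edge of $G$. Then $H$ and $G$ have the same components. A set with at most two outside neighbors in $H$ gains no outside neighbor from a skipped pair. So $G$ is admissible if and only if $H$ is.

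The graph $H$ has no $4$-connected subgraph, because the last edge of such a subgraph would have been skipped. By Mader's theorem, average degree at least $12$ forces such a subgraph \cite[Theorem 1.4.3]{Die}. Hence $H$ has fewer than $6\nu$ edges, and there are $(2\nu)^{O(\nu)}$ possible outcomes $H$. Each outcome is the event that fewer than $6\nu$ given pairs are present and certain others are absent. This event has cost at most $2^{6\nu}$.

(2) The value of a coloring depends only on its colored soft graph $H$ and on the partition $\pi$ of $V$ into hard components, apart from the sign $(-1)^{\#\text{hard edges}}$. Fix $H$ and $\pi$, and sum this sign over the hard edge sets for which the whole graph avoids a given $Z$. The result is either zero or a product, over the blocks of $\pi$, of signed counts of connected spanning subgraphs. Each signed count is at most the number of spanning trees in absolute value \cite{Pen}, so the product is at most $\nu^\nu$.

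Thus the total coefficient of $(H,\pi)$ in the sum over $\mathcal G$ is $(2\nu)^{O(\nu)}$. If it is non-zero, then $(H,\pi)$ comes from some coloring of a graph in $\mathcal G$, and the hypothesis applies. Summing over $\pi$ and $H$ gives the bound
$$(2\nu)^{O(\nu)}(1+3\sqrt\eta)^{\nu^2}\,b.$$
This is at most $b\,\eta^{-\nu/8}$, since $\nu\le5T$ and $c_0$ is small.
\end{proof}

We record one consequence. Fix the labels of a set of at most $2D$ roots, and let $\mathcal G$ be a tame family of admissible graphs with $\iota$ internal vertices and at most $5T$ vertices in total. Apply Propositions \ref{norm} and \ref{cancel} with $A=B$ equal to the set of all roots, and with $f=g$ a normalized point mass. Such a diagram is middle, and (i) and (ii) hold trivially. We obtain
\begin{equation}\label{entry}
\Big|\sum_{G\in\mathcal G}\ \sum_{\text{internal labels}}\ \prod_{v\text{ internal}}m_{j_v}\prod_{vw\in G}h(j_v,j_w)\Big|\le N^{2D}\eta^{\iota/2}.
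\end{equation}

The last proposition turns approximate constraints into exact ones. A rounding step with this purpose also appears in \cite{GJJPR}. Our proof is a discrete form of H\"ormander's $L^2$ method \cite{Hor}. Let $(w_a)$ be a Euclidean orthonormal basis of the space of vectors $(\langle\xi,u_j\rangle)_{j\in[N]}$, and put $\ell_a=\sum_jw_{aj}(\beta_j-m_j)$. The equations $\ell_a=0$ are equivalent to $\sum_j(\beta_j-m_j)u_j=0$.

\begin{proposition}\label{repair}
Suppose that $\pE_0[\ell_a\beta^S]$ is negligible for all $a$ and all $|S|<2D$. Then the moments of the non-empty sets can be changed by negligible amounts so that all these quantities vanish.
\end{proposition}

\begin{proof}
By (A1) and (A2),
$$\sum_aw_{aj}^2=u_j^T\Big(\sum_lu_lu_l^T\Big)^{-1}u_j=O(\Lambda\tau^2)\le\frac1{8D}.$$
For a function $y$ on sets put $(\partial_ay)(S)=\sum_{j\notin S}w_{aj}y(S\cup j)$. These operators commute. In the unweighted inner product, $\partial_a\partial_b^*-\partial_b^*\partial_a$ is multiplication by $\one_{a=b}-2\sum_{j\in S}w_{aj}w_{bj}$.

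Call a tuple $(r_a)$ of functions on $d$-sets \emph{closed} if $\partial_ar_b=\partial_br_a$ for all $a,b$. For a closed tuple and $d\le2D$,
$$\Big\|\sum_a\partial_a^*r_a\Big\|_2^2=\sum_{a,b}\|\partial_ar_b\|_2^2+\sum_a\|r_a\|_2^2-2\sum_S\sum_{j\in S}\Big(\sum_aw_{aj}r_a(S)\Big)^2\ge\frac12\sum_a\|r_a\|_2^2.$$
So the map $y\mapsto(\partial_ay)_a$ into the closed tuples has an adjoint which is bounded below. It is therefore onto, with a right inverse of norm at most $\sqrt2$.

Let $y(S)$ be the current moments, and let $r_a(S)$ be the current value of the functional on $\ell_a\beta^S$. Then
$$r_a(S)=(\partial_ay)(S)+\Big(\sum_{j\in S}w_{aj}-\sum_jw_{aj}m_j\Big)y(S).$$
Suppose that the $r_a$ vanish on sets of size less than $d$. For $|S|=d-1$, the value of the functional on $\ell_a\ell_b\beta^S$ is then $(\partial_br_a)(S)$. It is symmetric in $a,b$, so $(r_a)$ is closed on $d$-sets. We can thus cancel it by changing $y$ on $(d+1)$-sets. This does not affect smaller sets, and it multiplies the total error by at most $N^{O(1)}$. Repeat for $d=0,\dots,2D-1$.
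\end{proof}

\subsection{Proof of Theorem \ref{det}}

\textbf{Step 1: The linear equations.} Let $|S|<2D$. We split the sum $\sum_lm_lu_lR(S,l)$ according to the edges at the root with label $l$.
\begin{itemize}
\item The graphs where this root is isolated contribute $(\sum_lm_lu_l)R(S)$.
\item The graphs where its only neighbor is another root contribute $-(\sum_{j\in S}u_j)R(S)$, by Lemma \ref{kernel}(1).
\item Suppose that its only neighbor is an internal vertex $v$. Summing over $l$ removes the root and leaves the factor $-u_{j_v}$. Declare $v$ to be the new root. We get an admissible graph with one internal vertex fewer, in which the root has degree at least two.
\end{itemize}
The last operation is reversible. Indeed, take an admissible graph with a root $v$ of degree at least two, make $v$ internal, and attach a new root to it. The set $\{v\}$ has at least three neighbors. For a non-empty set $I$ of old internal vertices, $I\cup\{v\}$ loses the outside neighbor $v$ at worst, and gains the new root.

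The $\iota+1$ choices of $v$ turn the weight $1/(\iota+1)!$ into $1/\iota!$. So the third group cancels all the graphs where the root has degree at least two, except those with $T$ internal vertices. The latter form a tame family, because the degree condition has cost $O(\nu)$. By (\ref{entry}) their contribution is negligible. Using (\ref{hardcore}), we conclude that
$$\pE_0\Big[\beta^S\sum_l(\beta_l-m_l)u_l\Big]=\prod_{j\in S}m_j\cdot\Big(\sum_lm_lu_lR(S,l)+\Big(\sum_{j\in S}u_j-\sum_lm_lu_l\Big)R(S)\Big)$$
is negligible. The same argument applies with $w_{al}$ in place of $u_l$. Proposition \ref{repair} now gives a functional $\pE$ with $\pE[1]=1$ which satisfies the Boolean and the linear equations exactly, and whose moments differ negligibly from those of $\pE_0$. It remains to prove positivity.

\medskip\noindent\textbf{Step 2: Factorization.} Let $\mathcal F$ be the space of sequences $f=(f_0,\dots,f_D)$, where $f_d$ is a symmetric function on $[N]^d$. Give it the inner product with $\langle f,f\rangle=\sum_d\|f_d\|^2/d!$. Associate with $f$ the polynomial $P_f=\sum_{|S|\le D}f_{|S|}(S)\beta^S$. A class of diagrams with $|A|,|B|\le D$, closed under isomorphism, defines an operator on $\mathcal F$ through the bilinear form
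$$\sum_\nu\frac1{\nu!}\sum_{\alpha\text{ in the class, }V=[\nu]}\alpha(f_{|A|},g_{|B|}).$$
Equivalently, the operator fixes the labels on $A$ and sums over diagrams with $t$ further vertices, with weight $1/t!$. Since $\frac1{t_1!t_2!}=\frac1{(t_1+t_2)!}\binom{t_1+t_2}{t_1}$, composing operators corresponds to gluing diagrams.

Let $\mathcal M$, $\cL$ and $\cQ$ be the operators of all admissible diagrams, of the admissible left diagrams, and of the admissible middle diagrams, in each case with at most $T$ internal vertices. By (\ref{hardcore}),
$$\pE_0[P_f^2]=\langle f,\mathcal Mf\rangle.$$
By Proposition \ref{factor}, $\cL\cQ\cL^*-\mathcal M$ is the operator of the admissible diagrams which have more than $T$ internal vertices, while each of their three parts has at most $T$. These diagrams have at most $3T+4D\le5T$ vertices. For fixed $V,A,B$ they form a tame family: sum over the at most $9^\nu$ choices of $(s^-,s^+)$, and apply Proposition \ref{cancel}(1) to each part. There are at most $4^\nu$ choices of $(A,B)$. So (\ref{entry}) shows that
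\begin{equation}\label{approx}
\|\mathcal M-\cL\cQ\cL^*\|\ \text{ is negligible.}
\end{equation}
It also shows that $\|\cL\|\le N^{O(D)}$. The operator $\cL^*-I$ strictly lowers the level $d$, so a finite geometric series gives
\begin{equation}\label{inverse}
\|(\cL^*)^{-1}\|\le N^{O(D^2)}.
\end{equation}

\medskip\noindent\textbf{Step 3: The middle operator.} Call $\psi\in\mathcal F$ \emph{harmonic} if, for each $d\ge1$, the function $\psi_d$ vanishes when two arguments coincide and $\sum_lm_lu_l\psi_d(l,\cdot)=0$. We claim that
\begin{equation}\label{Q}
\langle\psi,\cQ\psi\rangle\ge\tfrac12\langle\psi,\psi\rangle\qquad\text{for harmonic }\psi.
\end{equation}
The operator $\cQ$ preserves levels, so we fix $d$. By Menger's theorem and admissibility, each component of an admissible middle diagram has the same positive number of vertices in $A$ and in $B$. Call this number its width. A component of width one has no internal vertices. It is a single vertex or a single edge, and these two possibilities add up to the operator $K=I+h$.

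Call the union of the remaining components the \emph{core}. Let $\mathcal K_{\nu,t}$ be the sum of the forms of all cores on $[\nu]$ with total width $t$ and at most $T$ internal vertices. Then, as a form on symmetric functions in $L^2(m^{\otimes d})$, the level $d$ block of $\cQ$ is
\begin{equation}\label{cores}
K^{\otimes d}+\sum_{t=2}^d\sum_{\nu\ge t}\frac{d!}{(d-t)!\,\nu!}\ \mathcal K_{\nu,t}\otimes K^{\otimes(d-t)}.
\end{equation}

Evaluate a colored core on functions $f,g$ which vanish when two arguments coincide. The value is zero if a hard path joins two vertices of $A$ or two vertices of $B$. Otherwise Proposition \ref{norm} applies. In that case every vertex of $A\cap B$ either lies on a soft edge or has a hard edge to an internal vertex, and these internal vertices are distinct. Hence $\nu\le2(e+\nu_0)$ and $\eta^{e+\nu_0}\le\eta^{e/2}\eta^{\nu/4}$. Proposition \ref{cancel} gives
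$$|\mathcal K_{\nu,t}(f,g)|\le4^\nu\eta^{\nu/8}\|f\|\|g\|.$$
Applying $K$ to the last $d-t$ arguments preserves the vanishing condition in the first $t$. So by Lemma \ref{kernel}(2), the form (\ref{cores}) at $\psi_d$ is at least
$$\Big((1-\tau)^d-(1+\tau)^d\,d\sum_{\nu\ge2}(4d\eta^{1/8})^\nu\Big)\|\psi_d\|^2\ge\tfrac12\|\psi_d\|^2.$$
This proves (\ref{Q}).

\medskip\noindent\textbf{Step 4: Positivity.} Suppose that $\cL^*f$ is harmonic. Since $m_j\ge1/N$, the coefficients of $P_f$ are at most $N^D\langle f,f\rangle^{1/2}$. Combining Step 1 with (\ref{approx}), (\ref{inverse}) and (\ref{Q}),
$$\pE[P_f^2]\ge\big(N^{-O(D^2)}-N^{O(D)}\eta^{T/2}\big)\langle f,f\rangle\ge0.$$

Call two polynomials of degree at most $D$ \emph{equivalent} if, modulo $\beta_j^2=\beta_j$, they differ by $\sum_a\ell_ag_a$ with $\deg g_a<D$. Because $\pE$ satisfies the equations exactly, it gives their squares the same value. It therefore suffices to show that every $P_g$ is equivalent to some $P_f$ with $\cL^*f$ harmonic.

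We use induction on the top level $d$ of $g$. The case $d=0$ is trivial. Write $g_d=\psi+\chi$, where $\psi$ is harmonic and $\chi$ is orthogonal to the harmonic functions. Then $g-(\cL^*)^{-1}\psi$ has top component $\chi$. By the definition of harmonicity, $\chi$ is a sum of functions supported on tuples with a repeated entry and of symmetrized products $w_a\otimes g_a$. The former do not contribute to the polynomial. Each of the latter contributes a multiple of the degree $d$ part of the multilinear form of $\ell_aP_{g_a}$. So the polynomial of $g-(\cL^*)^{-1}\psi$ is equivalent to one of degree less than $d$. This completes the induction and the proof of Theorem \ref{det}.\qed

\subsection{Proof of Proposition \ref{norm}}\label{deferred}

Assume that $\|f\|=\|g\|=1$ and that the diagram is non-empty. Fix $|A|$ disjoint paths from $A$ to $B$. Call the vertices of $A\cap B$ \emph{pinned}. A \emph{hard pair} is a component of the hard subgraph consisting of just one vertex of $A\setminus B$ and one of $B\setminus A$. An internal vertex is \emph{special} if it lies on a hard edge, or if it has exactly three edges and all are main. Put
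$$J=\#\{\text{special vertices}\}+\#\{\text{hard pairs}\}+\#\{\text{weak edges}\}.$$
An unpinned vertex is \emph{bad} if it is special or lies on a hard or weak edge. By (ii), a non-trivial hard component contains at most two unpinned roots. If it contains any, then it is a hard pair or it has an internal vertex. So there are at most $3J$ bad vertices. Every unpinned vertex lies on an edge, and therefore
\begin{equation}\label{count}
e+\nu_0\le3e+3J.
\end{equation}
We prove two bounds, one for large $J$ and one for small $J$. The first writes the diagram as a composition of operators, following the method of Mingo and Speicher \cite{MS}.

\begin{claim}\label{first}
$|\alpha(f,g)|\le\Lambda^{O(e)}\tau^J$.
\end{claim}

\begin{proof}
Add a source adjacent to $A$, a sink adjacent to $B$, and an edge between source and sink. By admissibility and the disjoint paths, the new graph is $2$-connected. By \cite{LEC} it has a vertex ordering from the source to the sink in which every other vertex has both an earlier and a later neighbor. Direct all edges forward. Call the edges from the source to $A$ and from $B$ to the sink \emph{legs}.

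Factor the kernel of each edge as $\langle\phi_i,\phi_j'\rangle$, and give one family to each end. For hard edges use $\pm\mathbf e_j$. For main edges use $(\pm x_j,\|x_j\|_2\mathbf e_j)$. For flat and weak edges use Lemma \ref{kernel}(3). The product of the two sizes is $1$ for a hard edge, $O(\Lambda\tau)$ for a weak edge and $O(\Lambda)$ otherwise. To a leg attach the family $\mathbf e_j/\sqrt{m_j}$, whose frame bound is one.

Fix the labels of the pinned vertices and of the hard pairs. The edge ends at these vertices become fixed vectors, whose norms are at most their sizes. Every other vertex $v$ defines the operator
$$T_v=\sum_jm_j\Big(\bigotimes_{\text{outgoing}}\phi_j\Big)\Big(\bigotimes_{\text{incoming}}\phi_j\Big)^T,$$
in which both products are non-empty. The sum over the free labels is obtained by composing these operators in order, each tensored with an identity. The composition is evaluated between $f$ and $g$, tensored with the fixed vectors. So the sum is bounded by the product of all these norms.

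We have $\|T_v\|\le\|\Phi_{\rm out}\|\|\Phi_{\rm in}\|$, where each $\Phi$ has columns $\sqrt{m_j}\bigotimes\phi_j$. Since $\phi_j\phi_j^T\preceq\|\phi_j\|_2^2I$, the norm $\|\Phi\|$ is at most the frame bound of any one chosen family times the sizes of the others. Each side has at most one leg, and we choose the leg if it is present. Thus $\|T_v\|$ is at most the product of the sizes of the edge ends at $v$. This already gives a factor $\tau$ for each weak edge.

At an internal vertex on a hard edge we choose the hard family instead, and gain a factor $\tau$. At an internal vertex with exactly three edges, all main, $T_v$ splits into eight blocks. The block with three factors $x_j$ has norm at most $\tau$ by (A3). Every other block contains the family $\|x_j\|_2\mathbf e_j$, whose frame bound is at most $\tau\sqrt\Lambda$. So $\|T_v\|\le\Lambda^{O(1)}\tau$.

Finally we sum over the fixed labels using the Cauchy--Schwarz inequality. A hard pair has one label $j$ and weight $m_j^2\le\tau^2m_j$, which gives the remaining factors of $\tau$.
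\end{proof}

\begin{claim}\label{second}
$|\alpha(f,g)|\le\Lambda^{O(e)}k^{4J-e/1000}$.
\end{claim}

\begin{proof}
\emph{Removing leaves.} A \emph{leaf} is an unpinned root with a single edge, which is main or flat. That edge belongs to the leaf's path. So the leaves in $A$ have distinct neighbors outside $A$, and the same holds for $B$. By (i) no two leaves are adjacent. Sum over the labels of the leaves. This applies operators of norm $O(\Lambda)$ to $f$ and $g$, deletes the leaves, and puts their neighbors in their place. Let $A',B'$ be the new root sets. The shortened paths are disjoint paths from $A'$ to $B'$.

Let $e'$ be the number of remaining main and flat edges. A vertex is adjacent to at most two leaves. If it is adjacent to a leaf and is not bad, then it keeps a main or flat edge, by admissibility or by (i). So there are at most $2(2e'+3J)$ leaves, and
\begin{equation}\label{eprime}
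e\le5e'+7J.
\end{equation}

\emph{An entrywise bound.} In the new diagram, let $d(v)$ be the number of main edges at $v$ plus twice the number of flat edges, and put
$$\omega(v)=1-\tfrac12\one_{A'}(v)-\tfrac12\one_{B'}(v)-\tfrac14d(v).$$
Bound the main edges by $\Lambda/\sqrt k$, the flat edges by $\Lambda/k$, and the others by $1$. By the Cauchy--Schwarz inequality, summing over a label costs $k$, $\sqrt k$ or $1$ according to whether the vertex lies in none, one or both of $A',B'$. This gives the bound $\Lambda^{O(e)}k^{\sum_v\omega(v)}$.

The bound can be improved. Let $E_0$ be an induced matching of main edges, each directed from a tail outside $B'$ to a head outside $A'$. Fix all unmatched labels. The other edges at matched vertices become bounded functions of a single label. So the sum over the matched labels is the form of $h_{\rm main}^{\otimes E_0}$ on a function of the tails and a function of the heads. We bound it by its operator norm $O(\Lambda)^{|E_0|}$. Each matched vertex is then measured in $L^2$ instead of $L^1$, which saves $\sqrt k$, while each matched edge loses its factor $1/\sqrt k$. Hence
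\begin{equation}\label{matching}
|\alpha(f,g)|\le\Lambda^{O(e)}k^{\sum_v\omega(v)-|E_0|/2}.
\end{equation}

\emph{Counting.} Every remaining vertex which is not bad has $\omega(v)\le0$. Indeed, before the leaves were removed, such a vertex had $d(v)\ge4$ if it was internal and $d(v)\ge2$ if it was an unpinned root. Absorbing a leaf lowers $\omega$ by $1/2$ and raises it by at most $1/2$.

Call $v$ \emph{tight} if it is not bad, $v\notin A'\cap B'$ and $\omega(v)=0$. Let $t$ be the number of tight vertices, and let $s$ be the sum of $d(v)$ over the other vertices. If $\omega(v)<0$, then $\omega(v)\le\min\{-\frac14,1-\frac14d(v)\}\le-d(v)/20$. Vertices of $A'\cap B'$ also have $\omega(v)\le-d(v)/20$, and bad vertices have $\omega(v)\le1-d(v)/20$. Therefore
$$\sum_v\omega(v)\le3J-s/20.$$

A tight vertex has degree at most four. If it is internal, it has at least three edges and $d(v)=4$, so one of its edges is main. If it is a root, it has at least two edges and $d(v)=2$, so the edge of its path is main. In either case it has a main edge which lies neither inside $A'$ nor inside $B'$. For all but at most $s$ tight vertices, the other end of this edge is tight as well.

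We thus get at least $(t-s)_+/2$ edges between tight vertices, each of which can be directed as required. In forming an induced matching, each of them excludes at most $24$ others. So we can take $|E_0|\ge(t-s)_+/50$. Since $2e'\le s+4t\le5s+4(t-s)_+$, the exponent of $k$ in (\ref{matching}) is at most
$$3J-\frac s{20}-\frac{(t-s)_+}{100}\le3J-\frac{e'}{200}\le4J-\frac e{1000},$$
where the last step uses (\ref{eprime}).
\end{proof}

If $J\ge e/8000$ we use Claim \ref{first}. Otherwise Claim \ref{second} and $k\ge1/\tau$ give the bound $\Lambda^{O(e)}\tau^{e/2000}$. By (\ref{count}), in both cases
$$|\alpha(f,g)|\le\Lambda^{O(e)}\tau^{(e+\nu_0)/24003}\le\eta^{e+\nu_0},$$
provided that $c_0$ is small enough. This proves Proposition \ref{norm}.\qed

\end{document}
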